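\documentclass[12pt,twoside]{amsart}
\usepackage{amsmath,amsthm,amsfonts,amssymb}
\usepackage[bookmarksnumbered,plainpages]{hyperref}

\newtheorem{thm}{Theorem}[section]
\newtheorem{lem}[thm]{Lemma}
\newtheorem{prop}[thm]{Proposition}
\numberwithin{equation}{section}

\DeclareMathOperator{\tr}{tr}
\DeclareMathOperator{\rk}{rk}
\DeclareMathOperator{\ch}{ch}
\newcommand{\K}{\mathcal K}
\newcommand{\Oo}{\mathcal O}
\newcommand{\PP}{\mathbb P}
\newcommand{\CC}{\mathbb C}
\newcommand{\Fr}{\mathrm{Fr}}

\begin{document}

\title[A criterion for Griffiths positivity]{\bf A Chern number criterion for Griffiths positivity of ample vector bundles on surfaces}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{abstract}
Griffiths' conjecture that every ample vector bundle carries a positively curved Hermitian metric is false on surfaces. We prove that it becomes true under a positivity condition on the second Chern character. An ample bundle of rank two is Griffiths positive if $c_1^2>2c_2$ and dual Nakano positive if $c_1^2>3c_2$, and both constants are optimal. In every rank, a Frobenius ample bundle on a surface is Griffiths positive.
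\end{abstract}

\maketitle

\section{Introduction}

Let $X$ be a complex projective manifold. Let $E$ be a holomorphic vector bundle over $X$, with dual $F=E^*$. A Hermitian metric $g$ on $F$ with Chern curvature $\Theta$ gives a Hermitian form on $TX\otimes F$,
\begin{equation*}
R_g(u)=-\sum_{i,j}g(\Theta_{i\bar j}v_i,v_j),\qquad u=\sum_i\partial_i\otimes v_i .
\end{equation*}
The bundle $E$ is Griffiths positive if, for some $g$, we have $R_g(u)>0$ on all nonzero decomposable tensors. It is dual Nakano positive if this holds on all nonzero tensors. Either property implies that $E$ is ample. Griffiths \cite{G} conjectured that ample bundles are Griffiths positive, and this is true on curves \cite{U,CF}.

Demailly \cite{De21,De22} proposed to construct positive metrics by solving a Monge--Amp\`ere type equation coupled to an equation of Hermitian--Yang--Mills type. Pan \cite{Pan} solved the first equation in the conformal class of a metric that is already Nakano positive. Recently Du and Xie \cite{DX} found an ample bundle of rank two on an abelian surface which is not Griffiths positive; see \cite{OA,LW} for further examples. So no such program can succeed for all ample bundles, and the problem is now to find algebraic conditions that do produce positive curvature.

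The main general result in this direction is that $E'\otimes\det E'$ is Griffiths positive \cite{MT}, and even Nakano positive \cite{Be}, when $E'$ is ample. In rank two on a surface, a bundle of this form always satisfies $c_1^2>3c_2$. The weaker inequality $c_1^2>2c_2$ appears in the ampleness criterion of Schneider and Tancredi \cite{ST} and in Pingali's vector bundle Monge--Amp\`ere equation \cite{Pin}.

We show that this weaker inequality suffices, and we extend it to all ranks. Write $\ch_2=\frac12(c_1^2-2c_2)$. For a torsion-free sheaf $S$, let $\mu_{\min}(S)$ be the least slope of a nonzero torsion-free quotient of $S$.

\begin{thm}\label{thm1}
Let $X$ be a smooth projective surface with a fixed polarization, and let $E$ be an ample vector bundle over $X$. Suppose that
\begin{equation*}
\ch_2(E/S)>0
\end{equation*}
for every saturated subsheaf $S\subset E$ such that $\rk(E/S)\geq2$ and either $S=0$ or $\mu_{\min}(S)>0$. Then $E$ is Griffiths positive.
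\end{thm}

In rank two only $S=0$ has to be tested, so no stability assumption is needed. In this case we also obtain dual Nakano positivity, which was the aim of \cite{De21}.

\begin{thm}\label{thm2}
Let $E$ be an ample bundle of rank two over a smooth projective surface.
\begin{itemize}
\item[(1)] If $c_1(E)^2>2c_2(E)$, then $E$ is Griffiths positive.
\item[(2)] If $c_1(E)^2>3c_2(E)$, then $E$ is dual Nakano positive.
\end{itemize}
Neither constant can be replaced by a smaller one.
\end{thm}

For example, a surface with ample cotangent bundle and positive signature carries a Hermitian metric of negative holomorphic bisectional curvature.

Following \cite{Gi,Ar}, we call $E$ Frobenius ample if $(X,E)$ has a model over a finitely generated subring of $\CC$ such that, on every closed fiber,
\begin{equation*}
H^i(\Fr^{e*}E\otimes\mathcal G)=0
\end{equation*}
for all coherent sheaves $\mathcal G$, all $i>0$ and all $e\gg0$. Here $\Fr$ is the absolute Frobenius morphism. For line bundles this is ordinary ampleness. With this definition of ampleness, Griffiths' conjecture is true on surfaces.

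\begin{thm}\label{thm3}
A bundle $E$ of rank $r\geq2$ over a smooth projective surface is Griffiths positive in each of the following cases.
\begin{itemize}
\item[(1)] $E$ is Frobenius ample.
\item[(2)] $E$ is ample, slope semistable with respect to $\det E$, and
\begin{equation*}
c_1(E)^2-2c_2(E)>\frac{r-2}{r^2}\,c_1(E)^2 .
\end{equation*}
\end{itemize}
\end{thm}

These results concern surfaces only. We do not treat Nakano positivity, and we do not solve Demailly's system. Instead, we use that Griffiths positivity is a linear condition on $g$. If it fails, the Hahn--Banach theorem provides a test tensor $Q$, as in \cite{DX}. The key step is to choose $g$ so that its mean curvature equals the partial trace of $Q$. This is possible by a theorem of Wang, Yang and Yau \cite{WYY}. A pointwise inequality then bounds the pairing of $R_g$ with $Q$ from below by $\ch_2$. The outcome is a singular metric, which may be degenerate along a subsheaf. Most of the remaining work consists in making it smooth and nondegenerate.

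For line bundles, the duality argument goes back to the work of Buchdahl \cite{Bu} and Lamari \cite{La} on the Nakai--Moishezon criterion. The idea of adapting an equation to the test object is due to Chiose \cite{Ch} and Popovici \cite{Po}. The gluing along curves is modeled on Demailly and P\u{a}un \cite{DP}.

Section \ref{sec:pre} collects the curvature formulas and the results that we quote. Section \ref{sec:int} contains the integral estimate. In Section \ref{sec:curve} we construct positive metrics along a curve, and in Section \ref{sec:reg} we regularize singular metrics. Theorem \ref{thm1} and the existence statements of Theorem \ref{thm2} are proved in Section \ref{sec:main}. Theorem \ref{thm3} and the optimality of the constants are proved in Section \ref{sec:app}.

\section{Preliminaries}\label{sec:pre}

From now on $X$ is a smooth projective surface and $dd^c=\sqrt{-1}\partial\bar\partial$. To treat both kinds of positivity at once, let $\K$ denote the set of decomposable tensors in the Griffiths case, and the set of all tensors in the dual Nakano case. A curve in $X$ may be singular and reducible.

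\subsection{Curvature formulas}
Let $g$ be a smooth metric with Chern connection $D$. For local holomorphic sections $v_1,v_2$ and $u=\sum\partial_i\otimes v_i$, differentiation gives
\begin{equation}\label{eq:levi}
\sum_{i,j}\partial_i\partial_{\bar j}\,g(v_i,v_j)=\Big|\sum_iD_iv_i\Big|_g^2+R_g(u).
\end{equation}
Given the value of $u$ at a point, we can choose the $v_i$ so that $\sum D_iv_i=0$ there. If that value is decomposable, we can also take $v_i=\xi_iv$ with $\xi\in\CC^2$ constant.

For a real $(1,1)$-form $\alpha=\sqrt{-1}\sum\alpha_{i\bar j}dz^i\wedge d\bar z^j$, put $(\alpha\otimes g)(u)=\sum\alpha_{i\bar j}\,g(v_i,v_j)$. Then
\begin{equation}\label{eq:conf}
R_{e^\varphi g}=e^\varphi(R_g+dd^c\varphi\otimes g).
\end{equation}

\begin{lem}\label{l:sum}
Let $N\subset N'\subset F$ be holomorphic subbundles. Let $g$ be a metric on $F$, and let $k$ be a metric on $N'/N$, viewed as a form on $N'$. Let $p:F\to N'$ be the $g$-orthogonal projection and put $\hat g=g+k(p\,\cdot,p\,\cdot)$. Then
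\begin{equation*}
R_{\hat g}(u)\geq R_g(u)+R_k(\bar u)\qquad\text{for }u\in TX\otimes N',
\end{equation*}
where $\bar u$ is the image of $u$ in $TX\otimes N'/N$.
\end{lem}

\begin{proof}
Apply \eqref{eq:levi} to sections of $N'$ for which the square term of the metric $g|_{N'}+k$ vanishes at the given point. We get
\begin{equation*}
R_{\hat g|_{N'}}(u)\geq R_{g|_{N'}}(u)+R_k(\bar u).
\end{equation*}
By \eqref{eq:levi} again, $R_{g|_{N'}}(u)=R_g(u)+|\beta u|_g^2$, where $\beta u\in F/N'$ is the class of $\sum D_iv_i$. This class does not depend on the metric. The same formula holds for $\hat g$. Since $g$ and $\hat g$ induce the same metric on $F/N'$, the two correction terms cancel.
\end{proof}

\subsection{Plurisubharmonic forms}
Let $h$ be a locally bounded measurable family of semipositive Hermitian forms on a bundle $G$. We call $h$ a psh form if
\begin{equation}\label{eq:psh}
\sum_{i,j}\partial_i\partial_{\bar j}\,h(v_i,v_j)\geq0
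\end{equation}
in the sense of distributions. In the dual Nakano case this is required for all local holomorphic sections $v_1,v_2$. In the Griffiths case it is required only for $v_i=\xi_iv$ with $\xi$ constant.

Both conditions are independent of coordinates. The Griffiths condition says that $h(v,v)$ is psh for holomorphic $v$. The dual Nakano condition says that
\begin{equation}\label{eq:inv}
dd^c\big(\sqrt{-1}\,h(\sigma,\sigma)\big)\geq0
\end{equation}
for all local holomorphic $G$-valued $1$-forms $\sigma=v_1dz^2-v_2dz^1$. The two conditions agree in rank one.

For a closed form $\alpha$, we call $h$ $\alpha$-psh if $e^{-\varphi}h$ is psh whenever $dd^c\varphi=\alpha$ locally. We call $h$ strictly psh if it is $\alpha$-psh for some K\"ahler form $\alpha$ on $X$.

We recall some standard facts; see \cite{BP,Ra}. In a chart with a holomorphic frame, convolution with a radial kernel preserves \eqref{eq:psh} and gives smooth forms $h_\rho$ that decrease to a representative of $h$. We always use this representative. The function $\log h(v,v)$ is psh on the total space of $G$, unless $h=0$. If $h$ is positive definite almost everywhere, then $\log\det h$ is psh, each $h_\rho$ is a metric, and $R_{h_\rho}\geq0$ on $\K$ by \eqref{eq:levi}.

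\begin{lem}\label{l:ker}
Let $h$ be a nonzero strictly psh form on a bundle $G$ over $X$. There is a saturated subsheaf $N\subsetneq G$ with $\ker h_x=N_x$ for almost all $x$. Off a finite set, $h$ descends to a strictly psh form on $G/N$ which is positive definite almost everywhere.
\end{lem}

\begin{proof}
Let $s=\rk G$. On the bundle of lines in $G$, consider the multiplier ideal of the weight $h(v,v)^{-s}$. It is coherent, so its zero set $V$ is algebraic. By Fubini's theorem and the Ohsawa--Takegoshi theorem, its restriction to almost every fiber is the multiplier ideal of $h_x(v,v)^{-s}$. The zero set of the latter is the set of lines in $\ker h_x$.

The linear spans of the fibers $V_x$ form an algebraic subbundle over a Zariski open subset of $X$. Let $N$ be its saturated extension. For a local section $v$ of $N$, the psh function $h(v,v)$ vanishes almost everywhere, hence everywhere. So $h$ descends to $G/N$, and \eqref{eq:psh} follows by using local holomorphic splittings.
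\end{proof}

\subsection{Prescribed mean curvature}
Let $\omega$ be a K\"ahler form. The mean curvature of a metric $g$ on $G$ is the self-adjoint endomorphism $K_g$ defined by
\begin{equation*}
g(K_gw,w)=R_g(\partial_1\otimes w)+R_g(\partial_2\otimes w),
\end{equation*}
where $\partial_1,\partial_2$ are orthonormal at the given point.

If $\mu_{\min}(G^*)>0$ with respect to $\omega$, then $G$ has a metric with $K_g>0$, by Li, Zhang and Zhang \cite{LZZ}. Once such a metric exists, every positive definite tensor is the Hermitian--Yang--Mills tensor of some metric on $G^*$, by Wang, Yang and Yau \cite{WYY}. In our notation these two results read as follows.

\begin{thm}[\cite{LZZ,WYY}]\label{t:wyy}
Suppose that $\mu_{\min}(G^*)>0$. For every smooth positive definite Hermitian form $P$ on $G^*$, there is a smooth metric $g$ on $G$ such that
\begin{equation*}
g(K_gw,w)=P\big(g(\cdot,w),g(\cdot,w)\big)\qquad\text{for all }w\in G.
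\end{equation*}
\end{thm}

\section{The integral estimate}\label{sec:int}

In this section we work in the Griffiths case, and we turn the inequality $\ch_2>0$ into a strictly psh form. Put $dV=\omega^2/2$.

\begin{prop}\label{p:core}
Let $G$ be a bundle over $X$ with $\mu_{\min}(G^*)>0$ and $\ch_2(G)>0$. Then $G$ carries a nonzero $\epsilon\omega$-psh form, where
\begin{equation*}
\epsilon=\frac{2\pi\ch_2(G)}{c_1(G^*)\cdot[\omega]}.
\end{equation*}
\end{prop}

\begin{proof}
Let $\mathcal M$ be the set of measures with values in the semipositive Hermitian forms on $G$ whose total trace, for a fixed background metric, is one. This set is convex and weakly compact.

Take a chart with a potential $\varphi$ of $\epsilon\omega$, a smooth function $\chi\geq0$ with compact support in the chart, a constant vector $\xi$ and a holomorphic section $v$. After integration by parts,
\begin{equation}\label{eq:test}
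h\longmapsto\int\chi\,e^{\varphi}\,\partial_\xi\partial_{\bar\xi}\big(e^{-\varphi}h(v,v)\big)\,dV
\end{equation}
is a continuous linear functional on $\mathcal M$. Suppose that all these functionals are nonnegative at some $h\in\mathcal M$. Then each distribution $e^{-\varphi}h(v,v)$ is a nonnegative psh function, so it is locally bounded, and $h$ is the required form.

Suppose that there is no such $h$. By compactness, finitely many of the functionals \eqref{eq:test} cannot all be nonnegative at a point of $\mathcal M$. Separating the image of $\mathcal M$ from the nonnegative orthant, we find a finite sum $\ell$ of functionals \eqref{eq:test}, with data $(\chi_a,\xi_a,v_a)$, such that
\begin{equation}\label{eq:neg}
\ell<0\quad\text{on }\mathcal M.
\end{equation}
This inequality persists when further small terms are added. So we may assume that the Hermitian form
\begin{equation*}
P(\lambda,\lambda)=\sum_a\chi_a|\xi_a|_\omega^2\,|\lambda(v_a)|^2,\qquad\lambda\in G^*,
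\end{equation*}
is positive definite everywhere.

Let $g$ be the metric given by Theorem \ref{t:wyy}. Use $\omega$ and $g$ to regard $R=R_g$ as a self-adjoint endomorphism of $TX\otimes G$, and put
\begin{equation*}
Q=\sum_a\chi_a(\xi_a\otimes v_a)(\xi_a\otimes v_a)^*.
\end{equation*}
The equation for $g$ says that $R$ and $Q$ have the same partial trace over $TX$, namely
\begin{equation}\label{eq:trace}
K=K_g=\sum_a\chi_a|\xi_a|^2v_av_a^*.
\end{equation}
By the Cauchy--Schwarz inequality, the Hilbert--Schmidt norms satisfy
\begin{equation*}
|Q|^2=\sum_{a,b}\chi_a\chi_b|\langle\xi_a,\xi_b\rangle|^2|g(v_a,v_b)|^2\leq|K|^2 .
\end{equation*}
Since $\dim X=2$, we have $|\mathrm{Id}\otimes K|^2=2|K|^2$. By \eqref{eq:trace}, both $\langle R,\mathrm{Id}\otimes K\rangle$ and $\langle Q,\mathrm{Id}\otimes K\rangle$ equal $|K|^2$. Hence
\begin{equation*}
0\leq|R+Q-\mathrm{Id}\otimes K|^2=|R|^2+|Q|^2+2\langle R,Q\rangle-2|K|^2,
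\end{equation*}
and therefore
\begin{equation}\label{eq:key}
2\langle R,Q\rangle\geq|K|^2-|R|^2 .
\end{equation}

The Chern--Weil formulas are
\begin{equation*}
\int_X(|K|^2-|R|^2)\,dV=8\pi^2\ch_2(G),\qquad\int_X\tr K\,dV=2\pi\,c_1(G^*)\cdot[\omega].
\end{equation*}
Combining them with \eqref{eq:levi}, \eqref{eq:conf}, \eqref{eq:trace} and \eqref{eq:key}, we get
\begin{equation*}
\begin{split}
\ell(g)&\geq\int_X\big(\langle R,Q\rangle-\epsilon\tr K\big)\,dV\\
&\geq4\pi^2\ch_2(G)-2\pi\epsilon\,c_1(G^*)\cdot[\omega]=0 .
\end{split}
\end{equation*}
A positive multiple of $g$ lies in $\mathcal M$, so this contradicts \eqref{eq:neg}.
\end{proof}

\section{Metrics along a curve}\label{sec:curve}

In this section and the next, $E$ is ample, $F=E^*$, and $\K$ may have either meaning. We first fix two cutoff functions.

Let $\theta=\vartheta^2$, where $\vartheta$ is smooth and nondecreasing, vanishes exactly on $(-\infty,0]$, and equals $1$ on $[1,\infty)$. Then $\theta(\log\theta)''=2(\vartheta\vartheta''-\vartheta'^2)$ is bounded. Let $\gamma$ be smooth and convex, with $\gamma=0$ on $(-\infty,-1]$, $\gamma''\geq1$ on $[0,1]$, $0\leq\gamma'\leq3$, and $\gamma''$ bounded.

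Given a function $\psi\leq0$ and a large number $M$, we evaluate $\theta$, $\gamma$ and their derivatives at $\psi+M$. Write $\tau=\sqrt{-1}\partial\psi\wedge\bar\partial\psi$. By \eqref{eq:conf},
\begin{align}
R_{\theta k}&=\theta R_k+\big(\theta(\log\theta)''\tau+\theta'dd^c\psi\big)\otimes k\qquad\text{where }\theta>0,\label{eq:theta}\\
R_{e^{\eta\gamma}g}&=e^{\eta\gamma}\big(R_g+\eta(\gamma''\tau+\gamma'dd^c\psi)\otimes g\big).\label{eq:gamma}
\end{align}
We call the set $\{-M\leq\psi\leq-M+1\}$ the band. For $c>0$ and $0<\eta\leq c/24$, we put $\delta=e^{-cM/2}$. Then
\begin{equation}\label{eq:delta}
\delta\leq\delta e^{\eta\gamma}\leq Ce^{-3cM/8}.
\end{equation}
Constants denoted by $C$ do not depend on $M$.

\begin{prop}\label{p:curve}
For every curve $\Gamma\subset X$ there is a smooth metric $g$ on $F$ such that $R_g>0$ on all nonzero tensors lying over $\Gamma$.
\end{prop}

\begin{proof}
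Let $\Sigma$ be the singular set of the reduced curve $\Gamma$. By \cite{U,CF}, the pullback of $F$ to the normalization of $\Gamma$ has a metric $g_1$ with $R_{g_1}>0$.

Choose a metric $g_2$ on $F$ with $R_{g_2}>0$ on a small neighborhood $U$ of $\Sigma$. For instance, take $e^{|z|^2}$ times a constant metric near each point of $\Sigma$. Choose $\psi\leq0$, smooth on $X\setminus\Sigma$ and equal to $\log|z|^2$ on $U$. For small $c>0$, the metric $k=e^{c\psi}g_1$ has $R_k>0$ on $\Gamma\setminus\Sigma$. Moreover $k\leq Ce^{c\psi}g_2$.

With $\eta=c/24$, consider the metric
\begin{equation*}
g_3=\theta k+\delta e^{\eta\gamma}g_2\qquad\text{on }F|_{\Gamma\setminus\Sigma}.
\end{equation*}
We claim that $R_{g_3}>0$ for large $M$. By Lemma \ref{l:sum}, it suffices to add the curvatures of the two terms.

On $U$ we have $dd^c\psi\geq0$. So the second term has positive curvature there, which on the band is at least $\delta\eta\,\tau\otimes g_2$. The first term has nonnegative curvature off the band, and curvature at least $-Ce^{-cM}\tau\otimes g_2$ on the band. Since $\delta=e^{-cM/2}$, the sum is positive on $U$. Outside $U$ the first term is the fixed metric $k$, and the curvature of the second tends to zero by \eqref{eq:delta}. This proves the claim.

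Near $\Sigma$ we have $g_3=\delta g_2$. So $g_3$ extends to a smooth metric $g_4$ on $F$ that equals $\delta g_2$ near $\Sigma$. Then $R_{g_4}>0$ on all tensors near $\Sigma$, and on $T\Gamma\otimes F$ at the smooth points of $\Gamma$.

Let $s$ be the canonical section of $\Oo(\Gamma)$. Along $\Gamma$ the form $dd^c|s|^2$ is semipositive, and its kernel at a smooth point is $T\Gamma$. By \eqref{eq:conf} and compactness, $g=e^{A|s|^2}g_4$ has the required property for large $A$.
\end{proof}

\section{Regularization}\label{sec:reg}

In this section we replace singular forms by smooth ones, one step of a filtration at a time.

A saturated subsheaf $N\subset F$ is a subbundle off a finite set. We call $N$ \emph{good} if, for every curve $\Gamma$ containing this set, there is a smooth metric $g$ on $F$ such that $R_g(u)>0$ for all nonzero $u\in\K$ that lie over $\Gamma$ or belong to $TX\otimes N$. It suffices to check this after enlarging $\Gamma$. By Proposition \ref{p:curve}, the zero subsheaf is good. If $F$ is good, then $E$ is positive in the sense determined by $\K$.

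Fix a smooth metric $g_0$ on $F$. We use the same letter for the metrics that it induces on subquotients.

\begin{prop}\label{p:reg}
Let $N\subset N'\subset F$ be saturated subsheaves, with $N$ good. Suppose that, off a finite set, $G=N'/N$ carries a strictly psh form $h$ which is positive definite almost everywhere and satisfies $h\leq Cg_0$. Then $N'$ is good.
\end{prop}

\begin{proof}
Let a curve $\Gamma$ be given. Choose an ample effective divisor $B$ containing $\Gamma$ and all the exceptional points of $N$, $N'$ and $h$, so large that the following hold on $X\setminus B$.
\begin{itemize}
\item There are two rational functions that define an \'etale map $f:X\setminus B\to\CC^2$.
\item There is a frame of $F$, made of rational sections, that is adapted to $N\subset N'$.
\end{itemize}
Let $s$ be the canonical section of $\Oo(B)$. Choose a metric on $\Oo(B)$ with positive curvature $\omega_B$ and with $|s|\leq1$, and put $\psi=\log|s|^2$. Then $dd^c\psi=-\omega_B$ off $B$. For some $c>0$ the form $h$ is $2c\,\omega_B$-psh, so $h'=e^{2c\psi}h$ is psh on $X\setminus B$.

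\medskip
\noindent\emph{Step 1: convolution.}
In local holomorphic coordinates and frames on $X$, the differential $df$, the chosen frame and their inverses are meromorphic, with poles only along $B$. So they and their derivatives are bounded by powers of $1/|s|$. By the inverse function theorem, there are $a>0$ and an integer $m\geq1$ with the following property. Every $x\in X\setminus B$ has a neighborhood which $f$ maps biholomorphically onto the ball of radius $a|s(x)|^m$ about $f(x)$, and on which $|s|$ and the $g_0$-norms of constant sections of $G$ vary by a factor of at most $2$.

We may therefore convolve $h'$ at scale $\rho$, using the coordinates $f$ and the frame of $G$. This gives a single smooth metric $h'_\rho$ on the open set $\{a|s|^m>\rho\}$. Take $\rho=e^{-mM}$. For large $M$ this open set contains $\{\psi\geq-M-1\}$. The metric $k=e^{-c\psi}h'_\rho$ satisfies
\begin{equation}\label{eq:upper}
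R_k\geq c\,\omega_B\otimes k\quad\text{on }\K,\qquad k\leq Ce^{c\psi}g_0 .
\end{equation}

\medskip
\noindent\emph{Step 2: a lower bound.}
Put $\nu=c/(4m)$. The function $\log\det h$ is a psh weight on $\det G$, and it extends across the exceptional points. By Siu's theorem \cite{Siu}, the points where its Lelong number is at least $\nu$ lie on a curve. Let $\Gamma'$ be the union of this curve and $B$.

Since $N$ is good, we can choose a metric $g$ for the pair $(N,\Gamma')$. Write $|u|^2=(\omega_B\otimes g)(u)$. By compactness there are a neighborhood $U$ of $\Gamma'$ and constants $b,A>0$ such that, for $u\in\K$,
\begin{equation}\label{eq:background}
\begin{aligned}
R_g(u)&\geq b|u|^2&&\text{over }U,\\
R_g(u)&\geq b|u|^2-A|\bar u|^2&&\text{over }X\setminus U,\text{ if }u\in TX\otimes N'.
\end{aligned}
\end{equation}
As before, $\bar u$ is the image of $u$ in $TX\otimes G$.

The convolution $(\log\det h')_\rho$ is a convex function of $\log\rho$, and its slope decreases to the Lelong number as $\rho\to0$. The Lelong numbers are less than $\nu$ on the compact set $X\setminus U$. So there is a fixed scale at which all these slopes are less than $\nu$. By convexity in $\log\rho$ and the concavity of $\log\det$,
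\begin{equation*}
\log\det h'_\rho\geq(\log\det h')_\rho\geq\nu\log\rho-C\qquad\text{on }X\setminus U.
\end{equation*}
The eigenvalues of $h'_\rho$ are uniformly bounded above there. Since $\rho^\nu=e^{-cM/4}$, we conclude that
\begin{equation}\label{eq:lower}
k\geq C^{-1}e^{-cM/4}g_0\qquad\text{on }X\setminus U.
\end{equation}

\medskip
\noindent\emph{Step 3: gluing.}
Put $\eta=\min(c/24,b/6)$, and let $p:F\to N'$ be the $g$-orthogonal projection off $B$. Define
\begin{equation*}
\hat g=\delta e^{\eta\gamma}g+\theta\,k(p\,\cdot,p\,\cdot).
\end{equation*}
Near $B$ this equals $\delta g$. So $\hat g$ is a smooth metric on $F$, and $R_{\hat g}>0$ over $B$.

Now let $u\in\K$ be a nonzero element of $TX\otimes N'$ lying over $X\setminus B$. For large $M$, the set $\{\psi\leq-M+1\}$ is contained in $U$. We apply Lemma \ref{l:sum} together with \eqref{eq:theta}--\eqref{eq:delta} and \eqref{eq:upper}--\eqref{eq:lower}. There are three cases.

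Over $U$ and off the band, the second term of $\hat g$ is either zero or has nonnegative curvature. Hence
\begin{equation*}
R_{\hat g}(u)\geq\frac{\delta b}{2}|u|^2>0.
\end{equation*}
On the band we have
\begin{equation*}
R_{\hat g}(u)\geq\delta\Big(\frac b2|u|^2+\eta(\tau\otimes g)(u)\Big)-Ce^{-cM}\big(|u|^2+(\tau\otimes g)(u)\big).
\end{equation*}
This is positive for large $M$, because $\delta=e^{-cM/2}$. Finally, over $X\setminus U$ we have
\begin{equation*}
R_{\hat g}(u)\geq\frac{\delta b}{2}|u|^2+\big(C^{-1}e^{-cM/4}-Ce^{-3cM/8}\big)|\bar u|^2,
\end{equation*}
which is also positive for large $M$. Thus $N'$ is good.
\end{proof}

\section{Existence of positive metrics}\label{sec:main}

In this section we combine Propositions \ref{p:core} and \ref{p:reg}. We first extend Proposition \ref{p:core} to subsheaves of $F$. For a saturated subsheaf $N'\subset F$, let $N'^\perp\subset E$ be its annihilator.

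\begin{lem}\label{l:step}
Let $E$ be ample, let $N'\subset F$ be a nonzero saturated subsheaf, and put $W=E/N'^\perp$. Suppose that $\rk W=1$ or $\ch_2(W)>0$. Then there is a saturated subsheaf $N\subsetneq N'$ such that $N'/N$ carries a form as in Proposition \ref{p:reg}, in the Griffiths sense.
\end{lem}

\begin{proof}
Choose a sequence of point blowups $\pi:\tilde X\to X$ such that $\tilde W=\pi^*W/\text{torsion}$ is locally free. Then $\tilde W$ is a quotient of $\pi^*E$, and $\tilde W^*$ is a subbundle of $\pi^*F$. A general very ample curve in $\tilde X$ is finite over $X$, so $\tilde W$ is ample on it. Hence $\mu_{\min}(\tilde W)>0$ for every polarization of $\tilde X$.

We claim that $\ch_2(\tilde W)>0$. Suppose first that $\rk W=1$. For $H$ ample on $X$ and small $t>0$, the class $c_1(\tilde W)-t\pi^*H$ is nef, because $E$ is ample. So $c_1(\tilde W)^2\geq t^2H^2>0$.

In general $R^1\pi_*\tilde W=0$, since $\tilde W$ is a quotient of $\pi^*E$. The map $W\to\pi_*\tilde W$ is injective, with cokernel of finite length. So $\chi(\tilde W)\geq\chi(W)$, and the Riemann--Roch theorem gives
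\begin{equation*}
\ch_2(\tilde W)\geq\ch_2(W)+\tfrac12\,c_1(\tilde W)\cdot K_{\tilde X/X}\geq\ch_2(W).
\end{equation*}
The last inequality holds because $\det\tilde W$ is nef and $K_{\tilde X/X}$ is effective. This proves the claim.

Proposition \ref{p:core} now gives a nonzero strictly psh form on $\tilde W^*$. It is bounded by $C\pi^*g_0$, since $\tilde X$ is compact. Apply Lemma \ref{l:ker} and restrict to the open set on which $\pi$ is an isomorphism.
\end{proof}

\begin{proof}[Proof of Theorem \ref{thm1}]
We construct saturated subsheaves
\begin{equation*}
F=N_0\supsetneq N_1\supsetneq\cdots\supsetneq N_q=0
\end{equation*}
such that each $N_j/N_{j+1}$ carries a form as in Proposition \ref{p:reg}.

Suppose that $N_0,\dots,N_j$ have been constructed and that $N_j\neq0$. Let $i<j$, and let $G'$ be a nonzero subsheaf of $N_i/N_{i+1}$. Off a finite set, the form on $N_i/N_{i+1}$ restricts to a strictly psh form on $G'$ that is positive definite almost everywhere. Its determinant gives $\det G'$ a singular metric with strictly negative curvature current. So $\deg G'<0$.

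It follows that every nonzero subsheaf of $F/N_j$ has negative degree. Thus $S=N_j^\perp=(F/N_j)^*$ is zero or satisfies $\mu_{\min}(S)>0$. By hypothesis, $E/S$ has rank one or $\ch_2(E/S)>0$. Lemma \ref{l:step} then provides $N_{j+1}$.

The subsheaf $N_q=0$ is good. By Proposition \ref{p:reg}, the subsheaves $N_{q-1},\dots,N_0=F$ are good in turn. So $E$ is Griffiths positive.
\end{proof}

\begin{proof}[Proof of Theorem \ref{thm2}, (1) and (2)]
Part (1) is the rank two case of Theorem \ref{thm1}.

For part (2), we first construct a nonzero strictly psh form on $F$ in the dual Nakano sense. Write $c_i=c_i(E)$. Since $E$ is ample, $c_2>0$. On the bundle $\PP(E)$ of one-dimensional quotients, let $\zeta=c_1(\Oo(1))$, and let $L$ be the kernel of the map from the pullback of $E$ to $\Oo(1)$. Then $L=c_1-\zeta$ and $\zeta^2=c_1\zeta-c_2$, so
\begin{equation*}
(3\zeta-c_1)^3=9(c_1^2-3c_2)>0,\qquad L^2\cdot(3\zeta-c_1)=c_1^2-3c_2>0.
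\end{equation*}

We use Bogomolov's Riemann--Roch argument. Put $V_k=S^{3k}E\otimes(\det E)^{-k}$. The first inequality gives $\chi(V_k)>0$ for large $k$. By Serre duality, for large $k$,
\begin{equation*}
h^2(V_k)=h^0\big(V_k\otimes(\det E)^{-k}\otimes K_X\big)\leq h^0(V_k).
\end{equation*}
Hence $h^0(V_k)>0$, and $k(3\zeta-c_1)$ is the class of an effective divisor. By the second inequality, this divisor has an irreducible component $Y$ with $L^2\cdot Y>0$.

Write $Y\equiv a\zeta+\beta$, where $a\geq0$ and $\beta$ is a class on $X$. Then
\begin{equation*}
L^2\cdot Y=-ac_2-c_1\cdot\beta,\qquad L\cdot c_1\cdot Y=-c_1\cdot\beta.
\end{equation*}
So $L\cdot c_1\cdot Y>0$. Also $a>0$, since otherwise $\beta$ would be effective. Therefore, on a resolution $\tilde Y$ of $Y$, the line bundle $L$ is big and the projection $\phi:\tilde Y\to X$ is generically finite.

It follows that $L^*$ carries a nonzero $t\phi^*\omega$-psh form for some $t>0$. Pull it back by the surjection $\phi^*F\to L^*$, and sum over the fibers of $\phi$. The result is a nonzero bounded form $h$ on $F$. Direct image of currents commutes with $dd^c$ and preserves positivity. So \eqref{eq:inv} shows that $h$ is $t\omega$-psh in the dual Nakano sense.

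Let $N$ be the kernel of $h$ given by Lemma \ref{l:ker}. It has rank zero or one. In rank one, Lemma \ref{l:step} gives a form on $N$, and this form is strictly psh in both senses. So in either case $N$ is good in the dual Nakano sense, by Propositions \ref{p:curve} and \ref{p:reg}. Applying Proposition \ref{p:reg} to $N\subset F$ and $h$, we find that $F$ is good.
\end{proof}

\section{Applications and optimality}\label{sec:app}

In this section we verify the hypothesis of Theorem \ref{thm1} for the bundles of Theorem \ref{thm3}. We then show that the constants in Theorem \ref{thm2} cannot be lowered.

\subsection{Frobenius ample bundles}

\begin{proof}[Proof of Theorem \ref{thm3}(1)]
Fix a very ample line bundle $H$. On a closed fiber, $\Fr^{e*}E\otimes H^{-1}$ is $0$-regular for large $e$, hence globally generated. So $E$ is ample on that fiber. Since ampleness is open, $E$ is ample over $\CC$.

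Let $S\subsetneq E$ be saturated, with $S=0$ or $\mu_{\min}(S)>0$, and put $W=E/S$. The sheaf $S$ is reflexive on a surface, so it is locally free. By the Mehta--Ramanathan theorem, its restriction to a general curve $B$ in a high multiple of $H$ has $\mu_{\min}>0$, and is therefore ample. Enlarge the base ring so that these objects spread out, and pass to a general closed fiber, of characteristic $p$. The restriction $S|_B$ is still ample. For $e\geq e_0$, put
\begin{equation*}
t=p^{-e_0},\qquad\mathcal F_e=\Fr^{e*}\mathcal F\otimes H^{-tp^e}.
\end{equation*}
We take $e_0$ large, and then $e\gg e_0$.

First, $H^1(E_e)=H^2(E_e)=0$. Indeed, for any given $a$, the bundle $E_{e_0}$ is $(-a)$-regular once $e_0$ is large. By Mumford's theorem it is then a quotient of a direct sum $P_0$ of copies of $H^a$. The cohomology sequence shows that the kernel is $(a_0-a)$-regular, where $a_0$ depends only on $(X,H)$. So for $a>a_0$ there is an exact sequence
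\begin{equation*}
P_1\to P_0\to E_{e_0}\to0,
\end{equation*}
in which $P_0$ and $P_1$ are direct sums of ample line bundles. Frobenius pullback is exact, and $E_e=\Fr^{(e-e_0)*}E_{e_0}$. Serre's vanishing theorem now gives the assertion.

Second, $H^2(S_e)=0$. Indeed, $S_e\otimes K_X^{-1}$ is ample on $B$ when $t$ is small and $e$ is large. A nonzero map $S_e\to K_X$ vanishes to some finite order $j\geq0$ along $B$. It would induce a nonzero map from this ample bundle to $\Oo_B(-jB)$, which is impossible. The assertion follows by Serre duality.

Consequently $H^1(W_e)=H^2(W_e)=0$, so $\chi(W_e)\geq0$. Dividing by $p^{2e}$ and letting $e\to\infty$, we obtain
\begin{equation*}
\ch_2(W)-t\,c_1(W)\cdot H+\tfrac12t^2\rk(W)\,H^2\geq0.
\end{equation*}
Since $E$ is ample, $c_1(W)\cdot H>0$. As $t$ can be taken arbitrarily small, $\ch_2(W)>0$. So Theorem \ref{thm1} applies.
\end{proof}

\subsection{Semistable bundles}

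\begin{proof}[Proof of Theorem \ref{thm3}(2)]
Use the polarization $\alpha=c_1(E)/r$. Let $S\subset E$ be saturated, with $\rk S\leq r-2$, and with $S=0$ or $\mu_{\min}(S)>0$. A Harder--Narasimhan factor $S_i$ of $S$, of rank $r_i$, satisfies $0<c_1(S_i)\cdot\alpha\leq r_i\alpha^2$. By Bogomolov's inequality and the Hodge index theorem,
\begin{equation*}
2\ch_2(S_i)\leq\frac{c_1(S_i)^2}{r_i}\leq\frac{(c_1(S_i)\cdot\alpha)^2}{r_i\,\alpha^2}\leq r_i\alpha^2.
\end{equation*}
Thus $2\ch_2(E/S)\geq2\ch_2(E)-(r-2)\alpha^2>0$, and Theorem \ref{thm1} applies.
\end{proof}

\subsection{Optimality of the constants}

For Theorem \ref{thm2}(2) we use the example discussed in \cite{De22}. Let $X$ be a smooth compact quotient of the unit ball in $\CC^2$, and let $E=\Omega_X^1$. Then $E$ is ample and $c_1^2=3c_2$. The identity is a nonzero holomorphic $1$-form $\sigma$ with values in $F=TX$. If $R_g$ were positive definite, then \eqref{eq:levi} would give
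\begin{equation*}
\int_Xdd^c\big(\sqrt{-1}\,g(\sigma,\sigma)\big)>0,
\end{equation*}
contrary to Stokes' theorem. So $E$ is not dual Nakano positive.

For Theorem \ref{thm2}(1) we twist the bundles of Du and Xie. We use two facts from \cite{DX}.
\begin{itemize}
\item[(a)] There is a polarized abelian surface $(X,H)$ with a bundle $E_0=L_1\oplus L_2$ such that $\det E_0=H^5$ and the constant curvature of each $L_i$, relative to $H$, has trace $5$ and determinant $-5/2$. The proof of their Theorem 1.1 gives ample holomorphic structures on the underlying smooth bundle that are arbitrarily $C^1$-close to $E_0$.
\item[(b)] Suppose that two line bundles on an abelian surface have constant curvature, each with a negative eigenvalue. Then no holomorphic structure sufficiently $C^1$-close to their direct sum is Griffiths semipositive. This is the criterion of \cite[\S2.2]{DX}, applied to the test tensor $\sum\xi_i\xi_i^*\otimes p_i$. Here $\xi_i$ is a negative eigenvector for the $i$-th line bundle, and $p_i$ is the projection onto the dual of that line bundle.
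\end{itemize}

The negative eigenvalue in (a) is $-t_0$, where $t_0$ is the positive root of $t^2+5t-5/2$. Choose positive integers $k,m$ with $t=k/m^2<t_0$, and let $[m]$ denote multiplication by $m$ on $X$. Both summands of $[m]^*E_0\otimes H^k$ still have a negative eigenvalue.

Take an ample $E$ as in (a), sufficiently close to $E_0$. Then $E'=[m]^*E\otimes H^k$ is ample, and by (b) it is not Griffiths semipositive. On the other hand,
\begin{equation*}
\frac{c_1(E')^2-2c_2(E')}{c_1(E')^2}=\frac{2(t^2+5t-5/2)}{(5+2t)^2},
\end{equation*}
which tends to zero as $t\to t_0$. Hence the ratio $c_1(E')^2/c_2(E')$ comes arbitrarily close to $2$. This completes the proof of Theorem \ref{thm2}. \qed

\end{document}
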